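\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\bH}{\mathbf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ent}[2]{\mathcal H\left(#1\,\middle|\,#2\right)}

\title{Long-time behaviour and unique ergodicity for the hyperbolic $P(\Phi)_2$ model on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the renormalized damped wave equation driven by space-time white noise on the whole plane. For any polynomial interaction at weak coupling, and for the quartic one in its entire high temperature phase, the Gibbs measure is the only tempered invariant measure. It attracts exponentially fast every initial law whose local entropy grows polynomially. The proof rests on an entropy decay estimate for the lattice Langevin system which is uniform in the mesh and in the volume. The method also gives a uniform log-Sobolev inequality for all weakly coupled $P(\Phi)_2$ measures.
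\end{abstract}

\section{Settings and main results}

The hyperbolic $P(\Phi)_2$ model on the plane is the equation
\begin{equation}\label{EqWave}
\partial_t^2\phi+\gamma\partial_t\phi+(1-\Delta)\phi+\lambda\,\wick{P'(\phi)}\ =\ \sqrt{2\gamma}\,\partial_tW,\qquad (t,x)\in\R_+\times\R^2,
\end{equation}
where $\gamma,\lambda>0$, $P$ is a polynomial, $W$ is a cylindrical Wiener process on $L^2(\R^2)$ and the colons denote Wick renormalization. It is the kinetic Langevin dynamics of the Euclidean $P(\Phi)_2$ field, also called its canonical stochastic quantization \cite{RSS}.

Its discretization is a system of kinetic particles, one per site. For $1/\eps,L\in\mathbb N$, let $\Lambda=\eps\mathbb Z^2/L\mathbb Z^2$. Write $\int f=\eps^2\sum_\Lambda f$, and endow $\R^\Lambda$ with the norm $|f|^2=\int f^2$, its gradient $\na$ and its Brownian motion $W$. Let $\partial$ be the forward difference gradient on $\Lambda$ and $\Gamma$ the kernel of $(1-\Delta)^{-1}$ on $\Lambda$. Set $\wick{\phi^k}=\mathrm{He}_k(\phi,\Gamma(0))$, where $\mathrm{He}_k(\cdot,c)$ is the monic Hermite polynomial with variance $c$. The system is
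\begin{equation}\label{EqLattice}
\left\{\begin{array}{rcl}
\dd\phi&=&v\,\dd t\\
\dd v&=&-\na U(\phi)\dd t-\gamma v\,\dd t+\sqrt{2\gamma}\,\dd W
\end{array}\right.
\end{equation}
with
\[
U(\phi)=\int\Big(\tfrac12|\partial\phi|^2+\tfrac12\phi^2+\lambda\,\wick{P(\phi)}\Big).
\]
Its invariant law $m_{\eps,L}$ is the product of $\mu_{\eps,L}\propto e^{-U}$ and of the standard Gaussian law in $v$.

On the torus, the invariant dynamics of \eqref{EqWave} was constructed in \cite{GKOT}. Tolomeo \cite{Tolomeo} proved that the Gibbs measure is ergodic, and that it is the only invariant measure satisfying a moment condition. On the plane, Oh, Tolomeo, Wang and Zheng \cite{OTWZ} constructed the dynamics at equilibrium for monomial interactions. Two questions then arise on the plane. Is there any other invariant measure? Do solutions started out of equilibrium converge? To our knowledge both have remained open, even for small $\lambda$. For the parabolic quartic model, uniqueness up to the critical point was proven by Bauerschmidt, Dagallier and Weber \cite{BDW}, by the method of Holley and Stroock \cite{HS}. That argument uses reversibility and smoothing, and \eqref{EqWave} has neither.

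There has been recent progress on rates. Barashkov, Di Ges\`u and Laarne \cite{BDL} obtain $L^2$ rates for singular stochastic wave dynamics. Li and Lu \cite{LLsG} obtain a uniform entropy decay for the lattice sine-Gordon model. For the two questions above, an $L^2$ rate is not enough. A law which differs from equilibrium everywhere typically has, in a disc of radius $R$, a density with $L^2$ norm of order $e^{cR^2}$, and the disc that matters at time $t$ has radius of order $t$.

We follow the strategy used by Monmarch\'e \cite{Monmarche} for mean field kinetic particles. He proves a hypocoercive decay of the \emph{entropy} for the finite system, at a rate independent of its size. Since entropy is only proportional to the size, the size may then grow with time, and a finite time comparison with the limit equation concludes. Here the finite speed of propagation plays the part of propagation of chaos. The first step needs a new argument: \cite{Monmarche}, like \cite{Villani}, requires a bounded Hessian, whereas $\na^2U$ is unbounded above and its lower bound diverges as $\eps\to0$.

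\begin{assu}\label{Hypo1}
The polynomial $P$ has degree $2p\geq4$ and a positive leading coefficient, and $\lambda\in(0,1]$. The other coefficients of $P$ may depend on $(\eps,L)$, provided they are bounded and converge as $(\eps,L)\to(0,\infty)$.
\end{assu}

The bound $\lambda\leq1$ is only a normalization. We write $\ent{\nu}{\mu}$ for the relative entropy. A law $\mu$ satisfies a log-Sobolev inequality with constant $\eta$ if $\ent{f\mu}{\mu}\leq\eta\int|\na f|^2/f\,\dd\mu$ for all probability densities $f$. We always take $\eta\geq1$.

\begin{thm}\label{ThmLattice}
Under Assumption \ref{Hypo1}, there exists $\theta>0$, depending only on $P$ and $\gamma$, with the following property. If $\mu_{\eps,L}$ satisfies a log-Sobolev inequality with constant $\eta$, then the law $m_t$ of any solution of \eqref{EqLattice} satisfies
\[
\ent{m_t}{m_{\eps,L}}\ \leq\ e^{1-\theta t/\eta}\,\ent{m_0}{m_{\eps,L}},\qquad t\geq0.
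\]
\end{thm}

The point is that $\theta$ depends neither on $\eps$ nor on $L$. It remains to know when the same is true of $\eta$. For $\lambda=1$ and
\begin{equation}\label{EqQuartic}
P(x)=\frac g4x^4+\frac12\left(r-1+6g^2\|\Gamma\|_{L^3}^3\right)x^2,
\end{equation}
Bauerschmidt and Dagallier \cite[Theorem 1.1]{BD} prove that $\eta$ is bounded in terms of $g$, $r$ and any upper bound on the susceptibility $\int\E[\phi(0)\phi(x)]\dd x$. (The term $\|\Gamma\|_{L^3}^3$ is bounded and convergent; we keep it to match their convention.) The susceptibility is bounded uniformly in $\eps,L$ for $r$ above a critical value $r_c(g)$, and unbounded for $r<r_c(g)$. Their proof uses correlation inequalities which are not available for a general $P$. We prove the following.

\begin{thm}\label{ThmLSI}
Under Assumption \ref{Hypo1}, there exists $\lambda_0>0$, depending only on $P$, such that for all $\lambda\leq\lambda_0$ and all $\eps,L$, the measure $\mu_{\eps,L}$ satisfies a log-Sobolev inequality with constant $9$.
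\end{thm}

We identify lattice fields with periodic functions on $\R^2$, constant on each cell $x+[0,\eps)^2$. The laws $\mu_{\eps,L}$ are then tight in $H^{-1}_{loc}$, by Lemma \ref{LemCoupling} below.

\begin{assu}\label{Hypo2}
Along a sequence $(\eps_n,L_n)\to(0,\infty)$, the measures $\mu_n=\mu_{\eps_n,L_n}$ satisfy a log-Sobolev inequality with a common constant $\eta$, and converge weakly to a law $\mu$.
\end{assu}

Up to extraction, this holds for \emph{any $P$ with $\lambda\leq\lambda_0$}, and for \emph{the quartic model \eqref{EqQuartic} with any $r>r_c(g)$}. The Gibbs measure $m$ is the product of $\mu$ and of white noise.

Let us say what a solution is. Let $\phi_\delta$ be the mollification of $\phi$ at scale $\delta$ by a fixed smooth compactly supported kernel. Let $c_\delta$ be the variance of the mollified free field of mass $1$ on $\R^2$, and $\wick{\phi_\delta^k}=\mathrm{He}_k(\phi_\delta,c_\delta)$. A process $\Phi=(\phi,\partial_t\phi)$, continuous in time with values in distributions, \emph{has Wick powers} if, for all $k\leq2p-1$ and $\kappa>0$, $\wick{\phi_\delta^k}$ converges in probability in $L^2_{loc}(\R_+;\CC^{-\kappa}_{loc})$. The limit is denoted $\wick{\phi^k}$. Such a process is a \emph{solution} if \eqref{EqWave} holds in the sense of distributions, with $W$ independent of $\Phi_0$. Splitting $\phi$ into a linear part and a remainder, and expanding the Hermite polynomials, gives the usual formulation of \cite{GKOT,OTWZ}.

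For $R\in(0,\infty]$, let $B_R$ be the open centred disc of radius $R$. Let $\HH_R(\Phi_t)$ be the entropy of the law of $\Phi_t|_{B_R}$ with respect to the corresponding marginal of $m$.

\begin{thm}\label{ThmPlane}
Under Assumptions \ref{Hypo1} and \ref{Hypo2}, solutions of \eqref{EqWave} are pathwise unique. A global solution exists for every initial law whose marginals on bounded discs are absolutely continuous with respect to those of $m$, and $m$ is invariant. Every solution satisfies
\[
\HH_R(\Phi_t)\ \leq\ e^{1-\theta t/\eta}\,\HH_{R+t}(\Phi_0),\qquad R\in(0,\infty],\ t\geq0.
\]
\end{thm}

Pinsker's inequality then gives:

\begin{cor}\label{CorTV}
Under the same assumptions, if $\HH_R(\Phi_0)\leq K(1+R)^a$ for all $R$, then the total variation distance on $B_R$ between $\Law(\Phi_t)$ and $m$ is at most
\[
2\sqrt K\,(1+R+t)^{a/2}e^{-\theta t/(2\eta)}.
\]
\end{cor}

No translation invariance is required. For instance, one may add any bounded function to the velocity of an equilibrium sample. The resulting law is singular with respect to $m$ unless that function is in $L^2$.

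Our last result makes no assumption of absolute continuity, even locally. Let $\chi_R$ be a smooth cut-off, equal to $1$ on $B_R$ and to $0$ outside $B_{R+1}$, with derivatives bounded uniformly in $R$. Call a law $\nu$ on $\mathcal S'\times\mathcal S'$ \emph{tempered} if, for all $k\leq2p-1$ and $\kappa>0$, $\wick{\phi^k_\delta}$ converges in $L^2(\nu;\CC^{-\kappa}_{loc})$ and $\E_\nu\|\chi_R\wick{\phi^k}\|^2_{\CC^{-\kappa}}$ grows at most polynomially in $R$. Call it \emph{invariant} if some solution has law $\nu$ at all times. Let $m^0$ be the product of the free field and of white noise. Set $\sigma=1/(4p)$, $\bH=H^{1-\sigma}\times H^{-\sigma}$ and
\[
\mathcal W_R(\nu,\nu')=\inf\left\{\E\left(1\wedge\|Z-Z'\|_{\bH(B_R)}\right),\ Z\sim\nu,\ Z'\sim\nu'\right\}.
\]

\begin{thm}\label{ThmUnique}
Under Assumptions \ref{Hypo1} and \ref{Hypo2}, $m$ is the only tempered invariant measure of \eqref{EqWave}.

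More generally, there exists $\theta'>0$, depending only on $P,\gamma,\eta$, such that the following holds. Let $\Phi$ be a solution for which, for some coupling of $\Phi_0$ with $\Psi\sim m^0$, the quantities
\begin{equation}\label{EqGrowth}
\E\|\chi_R(\Phi_0-\Psi)\|_{\bH},\qquad \E\int_0^R\|\chi_R\wick{\phi_t^k}\|^2_{\CC^{-\sigma/4}}\dd t\quad(k\leq2p-2)
\end{equation}
grow at most polynomially in $R$. Then for every finite $R$ there exists $K$ such that $\mathcal W_R(\Law(\Phi_t),m)\leq Ke^{-\theta't}$ for all $t\geq0$.
\end{thm}

The first statement is the analogue on the plane of the uniqueness theorem of \cite{Tolomeo}. In the second one, the growth of the Wick powers is a hypothesis; Corollary \ref{CorTV} needs no such hypothesis. We prove nothing on the plane at the critical point or at low temperature, where several Gibbs measures may coexist.

\bigskip

Section \ref{SecLangevin} contains a criterion for entropy decay in finite dimension. It is checked in Section \ref{SecLattice}, which proves Theorems \ref{ThmLattice} and \ref{ThmLSI}. Theorem \ref{ThmPlane} is the subject of Section \ref{SecLimit}, and Theorem \ref{ThmUnique} that of Section \ref{SecInvariant}.

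\bigskip

\textbf{Notation:} the constants $C,c>0$ may change at each occurrence and, from Section \ref{SecLattice} on, never depend on $\eps$ or $L$. We write $\CC^{-\kappa}=B^{-\kappa}_{\infty,\infty}(\R^2)$, and use the standard embeddings and product rules for Besov spaces \cite[Chapter 2]{BCD}.

\section{The Langevin diffusion}\label{SecLangevin}

In this section $U$ is any polynomial of degree $2p$ on a Euclidean space $\R^n$ with $U(x)\geq c|x|^{2p}-C$. This growth is only used qualitatively. Let $\mu\propto e^{-U}$, let $\mathcal G$ be the standard Gaussian law, and $m=\mu\otimes\mathcal G$. For $x,y\in\R^n$ and a symmetric matrix $D>-I$, set
\[
\mathcal B(x|y)=U(x)-U(y)-\na U(y)\cdot(x-y),\qquad J(D)=\tr\ell(D),
\]
where $\ell(a)=a-\ln(1+a)\geq0$.

We use the following form of Caffarelli's regularity theory \cite{CF}: the Brenier map between two positive, locally H\"older probability densities on a Euclidean space is a $C^1$ diffeomorphism of the whole space. The next identities are classical \cite{Cordero}.

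\begin{lem}\label{LemTransport}
Let $\nu=g\mu$ and $q=f\mu$ be probability laws with finite entropy, $f$ and $g$ being positive and locally Lipschitz. Let $\mathrm{id}+h$ be the Brenier map from $\nu$ to $q$, let $Z_0\sim\nu$ and $Z_1=Z_0+h(Z_0)$. Write $h$ and $D$ for $h(Z_0)$ and $\na h(Z_0)$, and suppose $h\cdot\na\ln g(Z_0)$ is integrable. Then $\mathcal D=\ent q\mu-\ent\nu\mu$ satisfies
\begin{align}
\mathcal D&=\E\left[h\cdot\na\ln g(Z_0)+\mathcal B(Z_1|Z_0)+J(D)\right],\label{EqId1}\\
\mathcal D+\E\,\mathcal B(Z_0|Z_1)&=\E\left[\na U(Z_1)\cdot h-\ln\det(I+D)\right].\label{EqId2}
\end{align}
The same holds on $\R^{1+n}$ for the potential $\widetilde U(t,x)=\frac12(t-t_0)^2+U(x)$.
\end{lem}

\begin{proof}
Finite entropy gives moments of order $2p$ in $x$ (and of order $2$ in $t$), so the terms involving $U$ are integrable. The Monge-Amp\`ere equation gives
\[
\mathcal D=\E\left[U(Z_1)-U(Z_0)-\ln\det(I+D)\right],
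\]
which is \eqref{EqId2}. An integration by parts gives $\E\tr D=\E[h\cdot(\na U-\na\ln g)(Z_0)]$. It is justified by inserting increasing cut-offs and using monotone convergence, since $\tr D$ is bounded below. This yields \eqref{EqId1}.
\end{proof}

Testing the kinetic equation against a Brenier map is an idea of Lu \cite{Lu}, for convex potentials; the Gaussian computation in Step 3 below is adapted from it. Space-time inequalities in this spirit, including for semiconvex potentials, are in \cite{LL1,LL2}, and their $L^2$ predecessors are \cite{AAMN,CLW}. Here we transport in space and time at once. The target is not the equilibrium but one step of the scheme of \cite{JKO}, which plays the role of the resolvent in \cite{DMS}. As a result, a lower bound on $\na^2U$ is only needed in the averaged form \eqref{EqCondition}. Set
\[
\mathcal B_-(y,h)=\max\left\{0,\,-\mathcal B(y+h|y),\,-\mathcal B(y|y+h)\right\}.
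\]

\begin{prop}\label{PropCriterion}
Suppose $\mu$ satisfies a log-Sobolev inequality with constant $\eta$. Suppose there is $\tau\in(0,1]$ such that
\begin{equation}\label{EqCondition}
\int\mathcal B_-(y,h(y))\,g\,\dd\mu\ \leq\ \frac14\int\Big(\frac{|h|^2}\tau+J(\na h)\Big)g\,\dd\mu
\end{equation}
for every positive $C^2$ function $g$ for which $h=\tau\na\ln g$ satisfies $\na h>-I$. Then the law $m_t$ of the Langevin diffusion \eqref{EqLattice} with potential $U$ satisfies
\[
\ent{m_t}m\leq e^{1-c_\gamma\tau t/\eta}\ent{m_0}m,
\]
where $c_\gamma>0$ depends only on $\gamma$.
\end{prop}

\begin{proof}
Write $\HH(t)=\ent{m_t}m$, which is nonincreasing. It suffices to prove
\begin{equation}\label{EqGoal}
t\,\HH(t)\leq C_\gamma\frac\eta\tau\HH(0),
\end{equation}
and to iterate over intervals of length $eC_\gamma\eta/\tau$.

\emph{Step 1: a law on space-time.} By density and lower semicontinuity, we may assume that $f_0=\dd m_0/\dd m$ is smooth, positive and constant outside a compact set. Then $f_t=\dd m_t/\dd m$ stays between the bounds of $f_0$. With $E=U+|v|^2/2$, we have $|\na^2U|\leq C(1+|E|)^{1-1/p}$, and $e^{E-\gamma nt}$ is a supermartingale along the diffusion. Differentiating the flow thus shows that $f_t$ is smooth, with derivatives $O(e^{\delta E})$ for all $\delta>0$, locally uniformly in time. For $t<0$, define $f_t$ by the backward Hamiltonian flow, so that $\HH(t)=\HH(0)$.

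The function $\bar f(t,x)=\int f_t(x,v)\mathcal G(\dd v)$ is locally Lipschitz on $\R^{1+n}$ and lies between two positive constants. Let $\mathcal K(t,x)$ be the entropy with respect to $\mathcal G$ of the conditional law of the velocity, and $\bar v(t,x)$ its mean. Then $|\bar v|^2\leq2\mathcal K$. With $k(t)=\int\mathcal K\bar f\,\dd\mu$,
\begin{equation}\label{EqSplit}
\HH(t)=\ent{\bar f(t,\cdot)\mu}\mu+k(t),\qquad\int_0^\infty k(t)\dd t\leq\frac{\HH(0)}{2\gamma}.
\end{equation}
The inequality follows from $\HH'=-\gamma\int|\na_vf_t|^2/f_t\,\dd m$ and the Gaussian log-Sobolev inequality.

Fix $t_0>0$ and let $\mathsf n$ be the standard Gaussian density on $\R$. Set $\tilde\mu=\mathsf n(t-t_0)\dd t\otimes\mu\propto e^{-\widetilde U}$ and $q=\bar f\tilde\mu$. By tensorization, $\tilde\mu$ satisfies a log-Sobolev inequality with constant $\eta$.

\emph{Step 2: a proximal step.} Let $\nu=g\tilde\mu$ minimize $\ent\nu{\tilde\mu}+\frac1{2\tau}W_2^2(\nu,q)$, where $W_2$ is the quadratic Wasserstein distance. Let $\na\varphi=\mathrm{id}+h$ be the Brenier map from $\nu$ to $q$. Moving $\nu$ along a smooth compactly supported vector field gives the Euler-Lagrange equation $\tau\na g=gh$ in distributions \cite{JKO}. In particular $g\in W^{1,1}_{loc}$.

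On the interior $O$ of the domain of the convex function $\varphi$, it follows that $g$ is a positive multiple of $\exp((\varphi-|\cdot|^2/2)/\tau)$. Outside $O$, $g=0$ almost everywhere. Since $\varphi$ is bounded below on bounded sets, $g$ would jump across $\partial O$, which is impossible in $W^{1,1}_{loc}$. So $O=\R^{1+n}$, and $g$ is positive and locally Lipschitz. Lemma \ref{LemTransport} applies, and $h=\tau\na\ln g$ is $C^1$. With the notation of that lemma, set
\[
\mathcal E=\E\left[|h|^2/\tau+J(D)\right]<\infty.
\]

Apply \eqref{EqCondition} to $g(t,\cdot)$ for each $t$. The corresponding field is the spatial part $h'$ of $h$, and its Jacobian is the spatial block $D'$ of $D$. Jensen's inequality in an eigenbasis of $D'$ gives $J(D')\leq J(D)$. The time variable contributes nonnegatively to $\mathcal B$. Hence $\E\mathcal B(Z_1|Z_0)$ and $\E\mathcal B(Z_0|Z_1)$ are both at least $-\mathcal E/4$, and \eqref{EqId1}, \eqref{EqId2} give
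\begin{equation}\label{EqLower}
\mathcal D\geq\tfrac34\mathcal E,\qquad\E\left[\na\widetilde U(Z_1)\cdot h-\ln\det(I+D)\right]\geq\tfrac23\mathcal D.
\end{equation}
The log-Sobolev inequality gives $\ent\nu{\tilde\mu}\leq\eta\tau^{-2}\E|h|^2\leq\frac{4\eta}{3\tau}\mathcal D$. Therefore
\begin{equation}\label{EqHq}
\ent q{\tilde\mu}\leq3\frac\eta\tau\mathcal D.
\end{equation}

\emph{Step 3: the kinetic equation.} Write $Z_1=(T,x)$. Given $Z_1$, draw $v$ from the conditional law of the velocity, and set $\tilde v=(1,v)$. Let $b=\mathrm{id}-(\na\varphi)^{-1}$, so that $b(Z_1)=h$ and $\na b(Z_1)=I-S$ with $S=(I+D)^{-1}>0$. Test the equation for $f_t$ against $\mathsf n(t-t_0)\,\tilde v\cdot b(t,x)$. This gives
\begin{equation}\label{EqTest}
\E\left[\tilde v\cdot(I-S)\tilde v\right]=\E\left[\na\widetilde U(Z_1)\cdot h\right]+\E\left[(T-t_0+\gamma1_{T>0})\,\bar v(Z_1)\cdot h'\right].
\end{equation}
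As before, cut-offs in $(t,x)$ are removed by monotone convergence, since $S>0$.

Let $S'$ be the spatial block of $S$ and $a=\det S/\det S'$ its Schur complement. Completing the square, and using $e^{1-a}\leq1/a$,
\[
\int e^{\frac12\tilde v\cdot(I-S)\tilde v}\,\mathcal G(\dd v)=e^{(1-a)/2}(\det S')^{-1/2}\leq(\det S)^{-1/2}.
\]
By the entropy inequality conditionally on $Z_1$, the left side of \eqref{EqTest} is at most $2\E\mathcal K(Z_1)+\E\ln\det(I+D)$. Together with \eqref{EqLower} and Young's inequality,
\[
\tfrac23\mathcal D\leq2\E\mathcal K(Z_1)+\tfrac14\E|h|^2+2\E\left[(|T-t_0|+\gamma)^2\mathcal K(Z_1)\right].
\]
Since $\E|h|^2\leq\frac43\mathcal D$, we get $\mathcal D\leq6\E[(1+(|T-t_0|+\gamma)^2)\mathcal K(Z_1)]$.

\emph{Step 4: conclusion.} With \eqref{EqSplit} and \eqref{EqHq}, this reads
\[
\int_\R\mathsf n(t-t_0)\HH(t)\dd t\leq19\frac\eta\tau\int_\R\mathsf n(t-t_0)\left(1+(|t-t_0|+\gamma)^2\right)k(t)\dd t.
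\]
Integrate over $t_0>0$. The left side is at least $\frac12\int_0^\infty\HH$. On the right side, the times $t>0$ are controlled by \eqref{EqSplit}. For $t<0$ we use $k(t)\leq\HH(0)$, the weight being integrable over $\{t<0<t_0\}$. Thus $\int_0^\infty\HH\leq C_\gamma\frac\eta\tau\HH(0)$, which implies \eqref{EqGoal}.
\end{proof}

\section{The lattice system}\label{SecLattice}

We return to the potential of \eqref{EqLattice} and write $\mu=\mu_{\eps,L}$. Until Lemma \ref{LemCoupling}, constants do not depend on $\lambda\in(0,1]$ either. The idea is to bound the lack of convexity on each unit square by a random constant, and then to show that this constant is small compared with a local gradient.

Let $Q_j=j+[0,1)^2$. The discrete norms $H^1(Q_j)$ and $W^{1,1}(Q_j)$ involve only the edges inside $Q_j$. Uniformly in $\eps$, $H^1(Q_j)$ embeds in $L^q(Q_j)$ for all $q<\infty$. Set $\|u\|_{\kappa,j}=\|\chi_2(\cdot-j)u\|_{\CC^{-\kappa}}$. For $\kappa\in(0,1)$ and lattice functions $u,F$,
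\begin{equation}\label{EqDuality}
\Big|\int_{Q_j}uF\Big|\leq C\|u\|_{\kappa,j}\,\|F\|_{L^1(Q_j)}^{1-\kappa}\,\|F\|_{W^{1,1}(Q_j)}^\kappa.
\end{equation}
Indeed, $1_{Q_j}F$ has total variation at most $C\|F\|_{W^{1,1}(Q_j)}$. Its $k$-th Littlewood-Paley block thus has $L^1$ norm at most $C\min(\|F\|_{L^1},2^{-k}\|F\|_{W^{1,1}})$, and we sum against $2^{k\kappa}$.

Fix $\kappa=1/(64p^2)$ and set
\[
\Xi_j(X)=1+\sum_{k=1}^{2p-1}\|\wick{X^k}\|_{\kappa,j},\qquad K_j(\phi)=\inf_{X+Y=\phi}\Xi_j(X)^{16p}\left(1+\|Y\|_{H^1(Q_j)}\right)^{1/2}.
\]
If $X$ is the lattice free field, with covariance $\Gamma$, then all the moments of $\Xi_j(X)$ are bounded uniformly in $\eps,L,j$, and this is true for any value of $\kappa>0$. This is the standard consequence of Gaussian hypercontractivity and of $0\leq\Gamma(x)\leq C(1+\ln_+(1/|x|))$; see \cite{DPD,MW}. We will often use the expansion
\begin{equation}\label{EqAppell}
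\mathrm{He}_n(X+Y,c)=\sum_k\binom nk\mathrm{He}_k(X,c)\,Y^{n-k}.
\end{equation}

\begin{lem}\label{LemPathwise}
Let $\phi,h\in\R^\Lambda$, $b_j=\int_{Q_j}h^2$ and $F_j=b_j/(1+b_j)$. Both $\mathcal B(\phi+h|\phi)$ and $\mathcal B(\phi|\phi+h)$ are at least
\[
\frac{1-\lambda}2|h|^2-\lambda\mathcal R(\phi,h),\qquad\text{where}\quad\mathcal R(\phi,h)=C\sum_jK_j(\phi)F_j.
\]
\end{lem}

\begin{proof}
The potential is affine in $\lambda$, and the claim is clear for $\lambda=0$, so we may take $\lambda=1$. With $\omega(t)=1-t$ or $\omega(t)=t$, the quantity to bound is at least
\[
\sum_j\Big(\frac12\|h\|^2_{H^1(Q_j)}+\int_0^1\omega(t)\int_{Q_j}\wick{P''(\phi+th)}\,h^2\,\dd t\Big).
\]
Fix $j$ and a decomposition $\phi=X+Y$. All norms are on $Q_j$. Let $b=b_j$ and
\[
A=\|h\|_{H^1}^2+\int_{Q_j}(1+|Y|+|h|)^{2p-2}h^2\ \geq\ \max(b,b^2).
\]
Expand by \eqref{EqAppell}. By homogeneity, $\int_0^1\omega(t)(Y+th)^{2p-2}\dd t\geq c(|Y|+|h|)^{2p-2}$. So the top order term and $\frac12\|h\|^2_{H^1}$ add up to at least $cA$.

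The other terms are multiples of $\int_{Q_j}\wick{X^k}F$, with $F=Y^ih^l$, $l\geq2$ and $i+l\leq2p-1$. The H\"older and Sobolev inequalities give
\[
\|F\|_{L^1}\leq A^{1-\frac1{2p-2}}b^{\frac1{2p-2}},\qquad\|F\|_{W^{1,1}}\leq C(1+\|Y\|_{H^1})^{2p}(1+A)^pA.
\]
Set $\beta=(1-\kappa)/(2p-2)\geq1/(4p)$ and $M=\Xi_j(X)(1+\|Y\|_{H^1})^{2p\kappa}$. By \eqref{EqDuality}, each of these terms is bounded by
\[
CM\,b^\beta A^{1-\beta}(1+A)^{p\kappa}.
\]
If $A\leq1$, this is at most $CM(b\wedge1)^\beta A^{1-\beta}$. If $A\geq1$, we use $b\leq(b\wedge1)\sqrt A$ and $p\kappa\leq\beta/4$ to get $CM(b\wedge1)^\beta A^{1-\beta/4}$. In both cases Young's inequality gives the bound $\delta A+C_\delta M^{4/\beta}(b\wedge1)$, for any $\delta>0$. Finally $M^{4/\beta}\leq\Xi_j(X)^{16p}(1+\|Y\|_{H^1})^{1/2}$. We take $\delta$ small and optimize over the decomposition.
\end{proof}

Let $w_j(x)=e^{-\mathrm{dist}(x,Q_j)/2}$ on $\Lambda$. Then $w_j\leq1$, $w_j=1$ on $Q_j$, and $\sum_jw_j\leq C$. The next lemma uses the decomposition of Da Prato and Debussche \cite{DPD} and a weighted energy estimate, as in \cite{MW,GH}, but for a tilted measure.

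\begin{lem}\label{LemLocal}
For every $\delta>0$ there exists $C_\delta$ such that, for all $j$ and all nonnegative $C^1$ functions $f\in L^1(\mu)$,
\[
\int K_jf\,\dd\mu\leq\delta\int|\sqrt{w_j}\,\na f|\,\dd\mu+C_\delta\int f\,\dd\mu.
\]
\end{lem}

\begin{proof}
By truncation and mollification, we may assume that $f$ is a smooth positive probability density, constant outside a compact set. Let $u=\na\ln f$. Consider the stationary solutions of
\[
\dd\phi=(-\na U+u)(\phi)\dd t+\sqrt2\,\dd W,\qquad\dd X=(\Delta-1)X\dd t+\sqrt2\,\dd W,
\]
with the same noise and independent initial values. At each time, $\phi$ has law $f\mu$ and $X$ is a free field. The difference $Y=\phi-X$ solves
\begin{equation}\label{EqY}
\partial_tY=(\Delta-1)Y-\lambda\,\wick{P'(X+Y)}+u(\phi).
\end{equation}
Write $w=w_j$ and $\omega_i=\max_{Q_i}w$, which is comparable to $w$ on $Q_i$. We test \eqref{EqY} against $wY$.

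On an edge, with bars denoting averages over its two ends, $\partial(wY)=\bar w\,\partial Y+\bar Y\partial w$ and $|\partial w|\leq\bar w/2$. Hence
\[
\int wY(1-\Delta)Y\geq c\int w\left(|\partial Y|^2+Y^2\right).
\]
For the nonlinearity, let $A_i=1+\|Y\|^2_{H^1(Q_i)}+\|Y\|^{2p}_{L^{2p}(Q_i)}$. On $Q_i$ the top order term is at least $c\,\omega_i\|Y\|_{L^{2p}(Q_i)}^{2p}$. The others are multiples of $\int_{Q_i}\wick{X^k}F$, with $F=wY^l$ and $l\leq2p-1$. We have $\|F\|_{L^1}\leq C\omega_iA_i^{1-1/(2p)}$ and $\|F\|_{W^{1,1}}\leq C\omega_iA_i^p$. By \eqref{EqDuality}, for any $\delta'>0$ they are bounded by
\[
C\omega_i\Xi_iA_i^{1-1/(4p)}\leq\delta'\omega_iA_i+C_{\delta'}\omega_i\Xi_i^{4p}.
\]
Set $\mathcal A=\int w(1+|\partial Y|^2+Y^2)$ and $\mathcal X=\sum_i\omega_i\Xi_i(X)^{4p}$, so that $\E\mathcal X\leq C$. Taking $\delta'$ small and using $\lambda\leq1$,
\begin{equation}\label{EqEnergy}
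\frac12\frac{\dd}{\dd t}|\sqrt wY|^2+c\mathcal A\leq C\mathcal X+|\sqrt wu|\,|\sqrt wY|.
\end{equation}

Divide by $\mathcal N=(1+|\sqrt wY|^2)^{1/2}$, which satisfies $1\leq\mathcal N\leq\sqrt{\mathcal A}$. This gives $\mathcal N'+c\sqrt{\mathcal A}\leq C\mathcal X+|\sqrt wu|$. Since $\E\mathcal N(0)<\infty$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\E\sqrt{\mathcal A}\,\dd t\leq C+C\int|\sqrt w\,\na f|\,\dd\mu.
\]
On the other hand, $K_j(\phi_t)\leq\delta\sqrt{\mathcal A}+C_\delta\Xi_j(X_t)^{32p}$ for any $\delta>0$. We conclude by averaging in time, since $\E K_j(\phi_t)=\int K_jf\,\dd\mu$ for all $t$.
\end{proof}

\begin{prop}\label{PropAverage}
For every $\delta>0$ there exists $C_\delta$ such that, for every positive $C^1$ function $g$ and every $C^1$ field $h:\R^\Lambda\to\R^\Lambda$ with symmetric Jacobian $\na h>-I$,
\[
\int\mathcal R(\phi,h(\phi))\,g\,\dd\mu\leq\int\Big(\delta|h||\na\ln g|+\delta J(\na h)+C_\delta|h|^2\Big)g\,\dd\mu.
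\]
\end{prop}

\begin{proof}
We may assume the right side is finite. Apply Lemma \ref{LemLocal} to $f=F_jg$ and sum over $j$. We have $\sum_jF_j\leq|h|^2$. Since $F_j\leq\sqrt{b_j}$, the Cauchy-Schwarz inequality gives
\[
\sum_jF_j|\sqrt{w_j}\,\na\ln g|\leq C|h||\na\ln g|.
\]
It remains to bound $\na F_j=2(1+b_j)^{-2}D(1_{Q_j}h)$, where $D=\na h$. Let $d_j$ be the operator norm of $\sqrt{w_j}D\sqrt{w_j}$. Since $w_j=1$ on $Q_j$,
\[
|\sqrt{w_j}\,\na F_j|\leq2\min(1,\sqrt{b_j})\,d_j\leq2b_j+2\min(d_j^2,d_j).
\]
Take a unit vector $e$ such that $z=\sqrt{w_j}\,e$ satisfies $|z\cdot Dz|=d_j$. The function $\ell$ is convex, $\ell(0)=0$ and $\ell(a)\geq\frac14\min(a^2,|a|)$. Since $|z|\leq1$, Jensen's inequality gives
\[
\tfrac14\min(d_j^2,d_j)\leq\ell(z\cdot Dz)\leq z\cdot\ell(D)z\leq\tr\left(w_j\ell(D)\right).
\]
The sum over $j$ of the right side is at most $CJ(D)$. Renaming $\delta$ concludes.
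\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLattice}]
By Lemma \ref{LemPathwise}, $\mathcal B_-\leq\mathcal R$. If $h=\tau\na\ln g$, then $|h||\na\ln g|=|h|^2/\tau$. So Proposition \ref{PropAverage} with $\delta=1/8$ gives \eqref{EqCondition} for $\tau=\min(1,1/(8C_{1/8}))$. This $\tau$ depends only on $P$, and Proposition \ref{PropCriterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLSI}]
We adapt the transport proof of \cite{Cordero}. Let $q=f\mu$, with $f$ smooth, positive and constant outside a compact set. We use Lemma \ref{LemTransport} with $g=1$, so that $\mathcal D=\ent q\mu$. Choose $\lambda_0$ such that $(1-\lambda_0)/2-\lambda_0C_{1/4}\geq1/4$. By Lemma \ref{LemPathwise} and Proposition \ref{PropAverage}, both $\E\mathcal B(Z_1|Z_0)$ and $\E\mathcal B(Z_0|Z_1)$ are at least $\frac14\E|h|^2-\frac14\E J(D)$. Then \eqref{EqId1} gives
\[
\mathcal D\geq\tfrac14\E|h|^2+\tfrac34\E J(D).
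\]
Let $S=(I+D)^{-1}$, so that $\tr(I-S)\leq\ln\det(I+D)$. An integration by parts and \eqref{EqId2} give
\[
\E\left[\na\ln f(Z_1)\cdot h\right]=\E\left[\na U(Z_1)\cdot h-\tr(I-S)\right]\geq\mathcal D-\tfrac14\E J(D)\geq\tfrac23\mathcal D.
\]
The left side is at most $2\sqrt{\mathcal D}\,(\int|\na f|^2/f\,\dd\mu)^{1/2}$. This proves the inequality with constant $9$, and a general $f$ follows by density.
\end{proof}

\textbf{Remark:} for the quartic model, no uniform entropy decay can hold when $r<r_c(g)$. Indeed, a decay like $e^{1-at}$ implies by linearization the same decay for variances. At equilibrium, the variance of $M=L^{-1}\int\phi$ is the susceptibility, and $\E(M_t-M_0)^2\leq t^2$. At $t=3/a$ the correlation of $M_0$ and $M_t$ is at most $1/2$, so the susceptibility is at most $9/a^2$.

\bigskip

The continuum limit will require one more estimate.

\begin{lem}\label{LemCoupling}
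There is a coupling $\phi=X+Y$, with $\phi\sim\mu_{\eps,L}$ and $X$ a lattice free field, such that for all $j$ and $q<\infty$,
\[
\E\int_{Q_j}|\partial Y|^2\leq C,\qquad\E\int_{Q_j}|Y|^q\leq C_q.
\]
\end{lem}

\begin{proof}
Take $f=1$ in the proof of Lemma \ref{LemLocal}. We choose a limit point, as $T\to\infty$, of the laws of $(X_t,Y_t)$ averaged over $t\in[0,T]$. The first bound follows from \eqref{EqEnergy}.

For the second, test \eqref{EqY} against $wY^{2n-1}$, for an integer $n\geq1$. On an edge $\{x,y\}$,
\[
\partial Y\,\partial(Y^{2n-1})\geq c\,|\partial Y|^2(|Y_x|+|Y_y|)^{2n-2}.
\]
The term where $\partial$ falls on $w$ is bounded by a small part of this, plus $Cw(Y_x^{2n}+Y_y^{2n})$, which the nonlinearity absorbs. Let $A_i$ be $1$ plus the integral over $Q_i$ of the above gradient term and of $Y^{2n+2p-2}$. It controls $\|Y^n\|^2_{H^1(Q_i)}$, so every Lebesgue norm of $Y$ on $Q_i$ is bounded by a power of $A_i$.

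The remaining terms are multiples of $\int_{Q_i}\wick{X^k}F$, with $F=wY^l$ and $2n-1\leq l\leq2n+2p-3$. They satisfy $\|F\|_{L^1}\leq C\omega_iA_i^{1-1/(2n+2p-2)}$ and $\|F\|_{W^{1,1}}\leq C\omega_iA_i^C$. With $\kappa$ small enough in terms of $n$, \eqref{EqDuality} absorbs them as before. Averaging in time bounds $\E A_j$.
\end{proof}

\section{The equation on the plane}\label{SecLimit}

From now on Assumption \ref{Hypo2} is in force, and $\mu$, $m$ are the measures on the plane.

\begin{lem}\label{LemWick}
For $k\leq2p-1$ and $\kappa>0$, uniformly in $j$,
\[
\sup_n\E_{\mu_n}\|\wick{\phi^k}\|^2_{\kappa,j}\leq C,\qquad\lim_{\delta\to0}\limsup_{n\to\infty}\E_{\mu_n}\|\wick{\phi^k}-\wick{\phi_\delta^k}\|^2_{\kappa,j}=0.
\]
The law $m$ is tempered. Moreover, under $\mu$ one can write $\phi=X+Y$, with $X$ a free field and $\sup_j\E\|Y\|^2_{H^1(Q_j)}<\infty$.
\end{lem}

\begin{proof}
For the lattice free field $X$, the two displayed statements hold with moments of any order. This is again the standard Gaussian estimate, since the lattice covariances converge in every $L^q_{loc}$.

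Take the coupling of Lemma \ref{LemCoupling}. For $|z|\leq1$ we have $\E\|Y(\cdot+z)-Y\|^2_{L^2(Q_j)}\leq C|z|$. Interpolating with the higher moments gives $\E\|Y(\cdot+z)-Y\|^q_{L^q(Q_j)}\leq C|z|^{1/2}$ for all $q\geq2$. So, with $\alpha=1/(8q)$, $Y$ is bounded in $L^q(\Omega;W^{2\alpha,q}_{loc})$, and $Y_\delta-Y\to0$ in $L^q(\Omega;W^{\alpha,q}_{loc})$, uniformly in $n$. By H\"older's inequality, $Y^l$ is bounded and $Y_\delta^l-Y^l\to0$ in $L^{q/l}(\Omega;W^{\alpha,q/l}_{loc})$. The product is continuous from $\CC^{-\alpha/2}\times W^{\alpha,q/l}$ to $\CC^{-\alpha/2-2l/q}$. Taking $q$ large, \eqref{EqAppell} gives the two statements for $\phi$.

By the triangle inequality and lower semicontinuity, $\wick{\phi_\delta^k}$ is then Cauchy in $L^2(\mu;\CC_{loc}^{-\kappa})$, with a limit whose local norms are bounded in $L^2(\mu)$ uniformly in $j$. So $m$ is tempered. The last claim follows by taking a limit point of the laws of $(X,Y)$.
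\end{proof}

\begin{lem}\label{LemStationary}
There is a solution $\Phi$ of \eqref{EqWave} with law $m$ at all times. For every probability density $F$ with respect to $m$, the law of $\Phi_t$ under $F(\Phi_0)\mathbb P$ has entropy at most $e^{1-\theta t/\eta}\ent{Fm}m$ with respect to $m$.
\end{lem}

\begin{proof}
Consider the stationary solutions of \eqref{EqLattice} along the sequence $(\eps_n,L_n)$. By Lemma \ref{LemWick}, $\phi$, $v$ and $\na U(\phi)$ are bounded in $L^2(\Omega;H^{-3}_{loc})$ at each time. So the processes $(\phi,v,W)$ are tight in $C(\R_+;H^{-4}_{loc})$. Take a limit point $(\Phi,W)$. It has marginals $m$, and $W$ is a cylindrical Wiener process independent of $\Phi_0$. By Lemma \ref{LemWick} and stationarity, $\Phi$ has Wick powers.

In the weak form of the lattice equation, replace $\wick{P'(\phi)}$ by $\wick{P'(\phi_\delta)}$. The error vanishes in $L^2(\Omega)$ as $n\to\infty$ and then $\delta\to0$. For fixed $\delta$, the other terms pass to the limit by continuity. Letting $\delta\to0$, we see that $\Phi$ is a solution.

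Let $F$ be a bounded continuous function of finitely many linear observables, with $\inf F>0$. Apply Theorem \ref{ThmLattice} to the initial law proportional to $Fm_{\eps_n,L_n}$. The initial entropies converge to $\ent{Fm}m$, the laws at time $t$ converge weakly, and the entropy is jointly lower semicontinuous. This proves the bound for such $F$. A general $F$ of finite entropy is a limit of these, in $L^1(m)$ and with convergent entropies, and lower semicontinuity applies again.
\end{proof}

Let $\mathcal L=\partial_t^2+\gamma\partial_t+1-\Delta$, and let $S(t)$ be the associated linear flow on pairs. It propagates at speed at most $1$. By Fourier transform, there is $\gamma'>0$ such that $\|S(t)\|\leq C_0e^{-\gamma't}$ on every space $H^a\times H^{a-1}$. Given a process $\Phi$ with Wick powers, set
\[
\mathcal V_t(\psi)=\lambda\sum_{k=1}^{2p-1}\frac1{k!}\wick{P^{(k+1)}(\phi_t)}\,\psi^k.
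\]
The product of $k\leq2p-1$ elements of $H^{1-\sigma}$ lies in $H^{1-k\sigma}\subset H^{1/2}$, and the product is continuous from $\CC^{-\sigma/4}\times H^{1/2}$ to $H^{-\sigma/2}$. Hence, with the norms of $\psi,\psi'$ taken in $H^{1-\sigma}$,
\begin{equation}\label{EqLipschitz}
\|\chi_R(\mathcal V_t(\psi)-\mathcal V_t(\psi'))\|_{H^{-\sigma/2}}\leq a_R(t)\left(1+\|\psi\|+\|\psi'\|\right)^{2p-2}\|\psi-\psi'\|,
\end{equation}
where $a_R(t)=C\sum_{k=0}^{2p-2}\|\chi_R\wick{\phi_t^k}\|_{\CC^{-\sigma/4}}$ is locally square integrable.

\begin{lem}\label{LemCone}
Let $\Phi,\Phi'$ have Wick powers and satisfy \eqref{EqWave} on $[0,T]$, with right hand sides which differ by $u\in L^2([0,T];L^2_{loc})$. Suppose that $\Phi_0'-\Phi_0$ is locally in $\bH$ on $B_\rho$. Then, almost surely, on the cone $\{|x|+t<\rho,\ t\leq T\}$, $\phi'-\phi$ is the only solution of
\begin{equation}\label{EqDifference}
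\mathcal L\psi+\mathcal V_t(\psi)=u,\qquad(\psi,\partial_t\psi)|_{t=0}=\Phi_0'-\Phi_0,
\end{equation}
for which $(\psi,\partial_t\psi)$ is locally in $C_t\bH$. In particular, if $u=0$ and $\Phi_0=\Phi_0'$ on $B_\rho$, then $\Phi=\Phi'$ on the cone.
\end{lem}

\begin{proof}
The difference $\psi=\phi'-\phi$ satisfies $\mathcal L\psi\in L^1_tH^{-\sigma}_{loc}$. By the linear estimate and finite speed of propagation, it has the stated regularity on the cone. We may then let $\delta\to0$, along a subsequence, in the expansion \eqref{EqAppell} of $\wick{P'(\phi_\delta+\psi_\delta)}$. This gives \eqref{EqDifference}.

Given two solutions of \eqref{EqDifference} and $\rho'<\rho$, let $n(t)$ be the norm of their difference in $\bH(B_{\rho'-t})$. The linear estimate and \eqref{EqLipschitz}, applied to extensions, give $n(t)\leq C\int_0^ta_\rho(s)n(s)\dd s$ with a finite random $C$. So $n=0$ by Gr\"onwall's lemma.
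\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPlane}]
Pathwise uniqueness is contained in Lemma \ref{LemCone}, and invariance in Lemma \ref{LemStationary}.

Take two copies of a solution, conditionally independent given $\Phi_0|_{B_\rho}$ and $W|_{[0,T]}$. By Lemma \ref{LemCone} they coincide on the cone. So the restriction of any solution to the cone is a measurable function of $(\Phi_0|_{B_\rho},W|_{[0,T]})$. In particular, solutions are adapted. For the stationary solution, these functions define a solution map $\Phi=\mathcal S(\Phi_0,W)$. If an initial law is locally absolutely continuous with respect to $m$, they are still almost surely defined and consistent. They yield a global solution, since convergence in probability is preserved by absolute continuity.

Now let $\Phi$ be any solution with $\HH_{R+t}(\Phi_0)<\infty$, and let $F$ be the density of its initial law on $B_{R+t}$. Tilting the stationary solution by $F$ gives a solution $\Phi'$, whose initial law has total entropy $\HH_{R+t}(\Phi_0)$. The pairs $(\Phi_0|_{B_{R+t}},W)$ and $(\Phi'_0|_{B_{R+t}},W')$ have the same law, so we can couple the two solutions in such a way that these pairs are equal. Then $\Phi_t=\Phi_t'$ on $B_R$ by Lemma \ref{LemCone}. Since restriction decreases the entropy, Lemma \ref{LemStationary} concludes.
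\end{proof}

\section{Invariant measures}\label{SecInvariant}

We first check that tempered invariant measures fall within the second part of Theorem \ref{ThmUnique}.

\begin{lem}\label{LemInvariant}
If a solution has the same tempered law at all times, then the quantities \eqref{EqGrowth} grow at most polynomially, for a suitable coupling.
\end{lem}

\begin{proof}
For the Wick powers this is the definition. Let $\Psi_t$ be a solution of the linear equation ($\lambda=0$), driven by the same noise and stationary with law $m^0$. Then
\[
\Phi_t-\Psi_t=S(t)(\Phi_0-\Psi_0)+Z_t,\qquad Z_t=-\lambda\int_0^tS(t-s)\left(0,\wick{P'(\phi_s)}\right)\dd s.
\]
By finite speed of propagation and the decay of $S$, uniformly in $t$ and for $R\geq1$,
\[
\E\|\chi_RZ_t\|_{\bH}\leq C\int_0^\infty e^{-\gamma's}(R+s)^C\dd s\leq CR^C.
\]
For the same reasons $S(t)(\Phi_0-\Psi_0)\to0$ in distributions, since the initial values are in $\mathcal S'$. The marginals of $(\Phi_t,\Psi_t)$ do not depend on $t$. Any limit point of its law as $t\to\infty$ is the desired coupling.
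\end{proof}

To conclude, we steer an equilibrium solution towards the given one by shifting the noise at low frequencies. This is an asymptotic coupling in the sense of \cite{HMS}; Girsanov shifts are also the main tool of \cite{Tolomeo} on the torus. On the plane, the cost of the shift diverges with the time horizon. We therefore cut time in two. The cost of the first half is dissipated by Theorem \ref{ThmPlane}, and the cost of the second half is small.

\begin{proof}[Proof of Theorem \ref{ThmUnique}]
The measure $m$ is tempered and invariant by Lemmas \ref{LemWick} and \ref{LemStationary}. By Lemma \ref{LemInvariant}, uniqueness follows from the second statement, which we now prove.

Glue the coupling in \eqref{EqGrowth} with that of Lemma \ref{LemWick}. This gives $\Phi_0^*\sim m$ such that $\E\|\chi_\rho(\Phi_0^*-\Phi_0)\|_{\bH}$ grows at most polynomially in $\rho$, the pair $(\Phi_0,\Phi_0^*)$ being independent of $W$. Fix a large $T\geq R$, and $\alpha>0$ to be chosen. Set
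\[
N=e^{\alpha T},\qquad\chi=\chi_{2T},\qquad a=a_{2T},\qquad Z=\chi(\Phi_0^*-\Phi_0).
\]
Let $\Pi$ be the Fourier projection on frequencies at most $N^{4p/\sigma}$. Define a stopping time by $\zeta=0$ if $\|Z\|_{\bH}>N$, and $\zeta=\inf\{t:\int_0^ta^2\geq N\}$ otherwise. By \eqref{EqGrowth} and Markov's inequality,
\begin{equation}\label{EqBad}
\mathbb P(\zeta<T)\leq CT^C/N.
\end{equation}

\emph{Step 1: the control.} On $[0,T]$, consider
\[
\mathcal L\psi=-1_{t<\zeta}(1-\Pi)\left(\chi\mathcal V_t(\psi)\right),\qquad(\psi,\partial_t\psi)|_{t=0}=1_{\|Z\|_{\bH}\leq N}\,Z.
\]
The operator $1-\Pi$ has norm at most $N^{-2p}$ from $H^{-\sigma/2}$ to $H^{-\sigma}$, and $\int_0^{T\wedge\zeta}a\leq\sqrt{TN}$. By \eqref{EqLipschitz}, on the set
\begin{equation}\label{EqDecay}
\sup_{t\leq T}e^{\gamma't}\|(\psi_t,\partial_t\psi_t)\|_{\bH}\leq2C_0N
\end{equation}
the Duhamel term has Lipschitz constant at most $CN^{-2p}\sqrt{TN}N^{2p-2}$ for this weighted norm. This is less than $1/2$ for large $T$. Picard iteration thus gives an adapted solution satisfying \eqref{EqDecay}.

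Set $u_t=1_{t<\zeta}\Pi(\chi\mathcal V_t(\psi_t))$. Then $\|u_t\|_{L^2}\leq C1_{t<\zeta}N^{4p-1}a(t)e^{-\gamma't}$. So, almost surely,
\begin{equation}\label{EqCost}
\int_{t_1}^T\|u_t\|_{L^2}^2\dd t\leq CN^{8p}e^{-2\gamma't_1},\qquad 0\leq t_1\leq T.
\end{equation}

\emph{Step 2: two shifted solutions.} Let
\[
W'_t=W_t+\frac1{\sqrt{2\gamma}}\int_0^{t\wedge T}u_s\dd s,\qquad W''_t=W_t+\frac1{\sqrt{2\gamma}}\int_0^{t\wedge(T/2)}u_s\dd s.
\]
By Girsanov's theorem and \eqref{EqCost}, the laws of $(\Phi_0^*,W')$ and $(\Phi_0^*,W'')$ have entropy at most $CN^{8p}$ with respect to that of $(\Phi_0^*,W)$. Thus $\Phi'=\mathcal S(\Phi_0^*,W')$ and $\Phi''=\mathcal S(\Phi_0^*,W'')$ are well defined and have Wick powers. We make three comparisons.

First, on $\{\zeta\geq T\}$, the function $\psi$ solves \eqref{EqDifference} on $[0,T]\times B_{2T}$, with initial value $\Phi_0^*-\Phi_0$. By Lemma \ref{LemCone}, $\Phi_T'-\Phi_T=(\psi_T,\partial_t\psi_T)$ on $B_R$. With \eqref{EqBad} and \eqref{EqDecay},
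\[
\mathcal W_R\left(\Law(\Phi_T),\Law(\Phi_T')\right)\leq CT^CN^{-1}+CNe^{-\gamma'T}.
\]

Second, apply Girsanov's theorem on $[T/2,T]$ only, then \eqref{EqCost} and Pinsker's inequality. The laws of $(\Phi_0^*,W')$ and $(\Phi_0^*,W'')$ are at total variation distance at most $CN^{4p}e^{-\gamma'T/2}$. Hence so are those of $\Phi_T'$ and $\Phi_T''$.

Third, $\HH_\infty(\Phi''_{T/2})\leq CN^{8p}$, because $\mathcal S$ sends the law of $(\Phi_0^*,W)$ to that of a stationary solution. After time $T/2$, $\Phi''$ is a solution driven by the increments of $W$, which are independent of $\Phi''_{T/2}$. By Theorem \ref{ThmPlane} and Pinsker's inequality, the law of $\Phi_T''$ is at total variation distance at most $CN^{4p}e^{-\theta T/(4\eta)}$ from $m$.

Since $\mathcal W_R$ is dominated by the total variation distance, we have obtained
\[
\mathcal W_R\left(\Law(\Phi_T),m\right)\leq CT^Ce^{-\alpha T}+Ce^{4p\alpha T}\left(e^{-\gamma'T/2}+e^{-\theta T/(4\eta)}\right).
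\]
The choice $(4p+1)\alpha=\min(\gamma'/2,\theta/(4\eta))$ proves the theorem with $\theta'=\alpha/2$.
\end{proof}

\end{document}
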